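\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{obs}[theorem]{Observation}
\newtheorem{problem}{Problem}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\supp}{supp}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}

\title{Tsirelson's norm without recursion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gowers asked whether every explicitly defined Banach space contains $c_0$ or some $\ell_p$. We show that Tsirelson's space itself is a counterexample. Call a nonnegative sequence $w$ \emph{peaked} if, for all $a\leq b$, at most $a$ of the terms $w_a,\dots,w_b$ exceed half of the largest one. The supremum of $\sum w_n|x_n|$ over peaked sequences $w\leq 1$ is equivalent to Tsirelson's norm, and the least height of a peaked majorant is equivalent to the dual norm. Schlumprecht's norm has an exact formula of a similar kind. We also consider a family of norms, indexed by linear orders, that includes those of Orlicz, Garling and Schreier. A countable order forces the presence of $c_0$ or $\ell_p$ if and only if it contains no copy of the rationals.
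\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The first infinite-dimensional Banach space with no copy of $c_0$ or $\ell_p$, $1\leq p<\infty$, was found by Tsirelson \cite{Ts}. Following Figiel and Johnson \cite{FJ}, one writes $T^*$ for his example and $T$ for its dual. The norm $\|\cdot\|_T$ is the limit of the norms on $c_{00}$ given by $\|x\|_0:=\|x\|_\infty$ and
\[
\|x\|_{m+1}:=\max\Big\{\|x\|_m,\ \sup\frac12\sum_{i=1}^d\|E_ix\|_m\Big\},
\]
where the supremum runs over intervals $E_1<\dots<E_d$ with $d\leq\min E_1$. Norms defined in terms of themselves later produced Schlumprecht's arbitrarily distortable space \cite{Sch} and the hereditarily indecomposable space of Gowers and Maurey \cite{GM}.

Casazza and Shura \cite{CS} asked how long this recursion has to run on vectors supported in $[1,n]$. Beanland and Hodor \cite{BH} proved that the answer is of order $\sqrt n$. They also point to a more basic problem, which is whether recursion is needed at all. The classical spaces given by direct formulas, such as those of Orlicz, Lorentz, James and Schreier, all contain $c_0$ or some $\ell_p$. Gowers \cite{Go1,Go2} observed that nobody had avoided these subspaces without Tsirelson's induction, and asked whether every explicitly defined space must contain one of them.

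Earlier work has pointed towards a positive answer. Stable spaces contain some $\ell_p$ \cite{KM}, and model-theoretic results in the same direction are due to Casazza and Iovino \cite{CI} and to Khanaki \cite{Kh}. Recently Argyros and Motakis \cite{AM} built an explicit norm from ingredients of the recursive constructions; the resulting space is $\ell_2$-saturated.

We give a negative answer. A finitely supported sequence $w\geq0$ is \emph{peaked} if
\begin{equation}\label{eq:peaked}
\#\big\{n\in[a,b]:\ 2w_n>\max(w_a,\dots,w_b)\big\}\leq a
\qquad\text{for all } 1\leq a\leq b.
\end{equation}

\begin{theorem}\label{th:T}
For all $x,f\in c_{00}$ we have
\begin{align*}
\|x\|_T&\leq\sup\Big\{\sum_n w_n|x_n|:\ w\text{ is peaked},\ w\leq1\Big\}\leq 6\|x\|_T,\\
\tfrac16\|f\|_{T^*}&\leq\inf\big\{\|w\|_\infty:\ w\text{ is peaked},\ w\geq|f|\big\}\leq384\|f\|_{T^*}.
\end{align*}
\end{theorem}

For comparison, Schreier's norm is the supremum of $\sum w_n|x_n|$ over the zero-one sequences with $|\supp w|\leq\min\supp w$. Thus $T$ is obtained from one counting condition in place of another. Replacing $|x_n|$ by $x_n^2$ and taking a square root gives a closed formula for the superreflexive space $T^{(2)}$ of \cite{FJ}.

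The second formula is the harder one, because it involves no convex hull. An implicit equation for the norm of $T^*$ was found by Ojeda-Aristizabal \cite{Oj}. We know of no earlier closed expression for it, even up to equivalence.

For Schlumprecht's space $S$ no constant is lost. Call a sequence of positive numbers $u_0,\dots,u_N$, $N\geq1$, \emph{graded} if $u_0=u_N=1$, its other terms are smaller than $1$, and the following holds whenever $a+1<b$. If the largest of $u_{a+1},\dots,u_{b-1}$ equals $\mu<\min(u_a,u_b)$ and occurs $r$ times among them, then
\[
\mu\log_2(r+2)\leq\min(u_a,u_b).
\]

\begin{theorem}\label{th:S}
For every $x\in c_{00}$ we have
\[
\|x\|_S=\sup\Big\{\sum_{j=1}^N\min(u_{j-1},u_j)\,|x_{n_j}|:\ n_1<\dots<n_N,\ (u_j)_{j=0}^N\text{ is graded}\Big\}.
\]
\end{theorem}

Next, we locate a point at which classical definitions stop producing $c_0$ and $\ell_p$. Let $L$ be a nonempty countable set, and let $\prec$ be either a strict linear order on $L$ or the relation $\neq$. A \emph{chain} is a finite sequence of pairs $(n_j,t_j)\in\N\times L$ with $n_i<n_j$ and $t_i\prec t_j$ for $i<j$. Let $M_{n,t}\colon[0,\infty)\to[0,\infty)$ be convex functions vanishing at $0$. Assume that, for each $n$, the function $\sup_tM_{n,t}$ is finite and not identically zero. The associated \emph{chain norm} on $c_{00}$ is
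\[
\|x\|:=\inf\{\lambda>0:\Phi(x/\lambda)\leq1\},\qquad\text{where}\quad
\Phi(x):=\sup_{\text{chains}}\sum_jM_{n_j,t_j}(|x_{n_j}|).
\]

A one-point set $L$ gives $c_0$. With $L=\N$, the choice $M_{n,t}=M_n$ gives the Orlicz and Nakano spaces. The choice $M_{n,t}(u)=v_tu^p$, with $v$ decreasing, gives Garling's spaces \cite{Ga} for the usual order and the Lorentz spaces for $\neq$. Schreier's space arises from the reversed order on $\N$, with $M_{n,t}(u)=u$ for $t\leq n$ and $M_{n,t}=0$ otherwise.

A linear order is \emph{scattered} if it contains no copy of the rationals. Let $\D$ be the set of dyadic rationals in $(0,1)$, let $s(k)$ be the sum of the binary digits of $k$, and put
\[
\rho\Big(\frac{k}{2^m}\Big):=\frac1{m\,2^{s(k)}}\qquad\text{for odd }k<2^m.
\]

\begin{theorem}\label{th:chain}
\textup{(i)} Suppose that $\prec$ is a scattered order or the relation $\neq$. In the completion of $c_{00}$ under any chain norm over $L$, every infinite-dimensional closed subspace contains $c_0$ or some $\ell_p$.

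\textup{(ii)} The completion of $c_{00}$ under
\begin{equation}\label{eq:dyadic}
\|x\|_\rho:=\sup\Big\{\sum_j\rho(t_j)|x_{n_j}|:\ n_1<n_2<\dots,\quad t_1<t_2<\dots\text{ in }\D\Big\}
\end{equation}
is reflexive, has a subsymmetric basis, and contains neither $c_0$ nor any $\ell_p$.

Consequently, a countable linear order is scattered if and only if every chain norm over it defines a space containing $c_0$ or some $\ell_p$.
\end{theorem}

Formula \eqref{eq:dyadic} is Garling's formula with the weight placed on $\D$ instead of $\N$. Chains in a dense order also underlie the Sierpi\'nski space, which Borodulin-Nadzieja, Farkas and Pelczar-Barwacz \cite{BFP} showed to contain every $\ell_p$ and the Schreier spaces of finite order.

Gowers's question is informal, so no example can exclude every reading of it. Our results show that a notion of explicitness for which the answer is positive has to reject both \eqref{eq:peaked} and \eqref{eq:dyadic}. Theorem~\ref{th:chain}(i) supplies such a notion for a broad class of sequence spaces. There is no conflict with \cite{CI,Kh}, since we do not claim that our formulas can be expressed in continuous logic. We have not found an equally simple formula for a hereditarily indecomposable space.

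The recursion leaves the definitions, but the proofs still use it. The usual tree of a norming functional is recovered from the relative sizes of the terms of a sequence, as with the Cartesian trees of Vuillemin \cite{Vu}. The grouping in Lemma~\ref{lem:three} is the device used to compare subsequences of the basis of $T$, see \cite{CJT,CS}. The vectors in Lemma~\ref{lem:vector} are a variant of the iterated averages used in \cite{AD}, and Lemma~\ref{lem:l1} follows the argument of \cite{FJ}. The table indicates where each formula is estimated.

\begin{center}
\begin{tabular}{c|c|c}
 & From below & From above\\ \hline
$T$ & Lemma~\ref{lem:major} & Lemma~\ref{lem:three}\\ \hline
$T^*$ & Corollary~\ref{cor:T} & Lemma~\ref{lem:dual}\\ \hline
$S$ & Section~\ref{sec:S} & Section~\ref{sec:S}\\ \hline
$\|\cdot\|_\rho$ & Lemma~\ref{lem:lp} & Lemma~\ref{lem:l1}
\end{tabular}
\end{center}

Section~\ref{sec:prelim} fixes notation and lists the results that we quote. Section~\ref{sec:peaked} compares peaked sequences with norming functionals. Section~\ref{sec:tools} develops the tools for the dual norm, and Section~\ref{sec:dual} completes the proof of Theorem~\ref{th:T}. Theorems~\ref{th:S} and~\ref{th:chain} are proved in Sections~\ref{sec:S} and~\ref{sec:chain}. Section~\ref{sec:open} contains some open problems.

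\section{Preliminaries}\label{sec:prelim}

Scalars are real, $\N:=\{1,2,\dots\}$, and intervals of integers are denoted by $[a,b]$. For $E,F\subseteq\N$ we write $E<F$ if $\max E<\min F$. Sequences are \emph{successive} if their supports are ordered in this way. We write $Ex$ for the restriction of $x$ to $E$. Inequalities between sequences are coordinatewise, and $f(x):=\sum_nf_nx_n$. A sequence is \emph{dyadic} if each of its nonzero terms is an integer power of $2$.

Intervals $E_1<\dots<E_d$ are \emph{admissible} if $d\leq\min E_1$. The norm of $T$ is monotone in $|x|$ and satisfies
\begin{equation}\label{eq:implicit}
\|x\|_T=\max\Big\{\|x\|_\infty,\ \sup\frac12\sum_{i=1}^d\|E_ix\|_T\Big\},
\end{equation}
with the supremum over admissible families. Let $W$ be the smallest set that contains the unit vectors $e_n$, and that contains $\frac12(g_1+\dots+g_d)$ whenever $g_1,\dots,g_d\in W$ are successive and $d\leq\min\supp g_1$. Then $\|x\|_T=\sup_{g\in W}g(|x|)$. For these facts see \cite{CS,AT}.

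The norm of $S$ is monotone in $|x|$ as well, and satisfies \cite{Sch}
\begin{equation}\label{eq:S}
\|x\|_S=\max\Big\{\|x\|_\infty,\ \sup_{k\geq2,\ E_1<\dots<E_k}\frac1{\log_2(k+1)}\sum_{i=1}^k\|E_ix\|_S\Big\}.
\end{equation}

We use the following classical results.

\begin{itemize}
\item[(p1)] In a space with a basis, every infinite-dimensional closed subspace contains a copy of the closed span of a block sequence. If the space contains $c_0$ or $\ell_p$, then some normalized block sequence is equivalent to the corresponding unit vector basis \cite{LT}.
\item[(p2)] A sequence equivalent to the basis of $\ell_1$ has a normalized block sequence $(y_j)$ with $\|\sum a_jy_j\|\geq\frac9{10}\sum|a_j|$. A space with an unconditional basis that contains neither $c_0$ nor $\ell_1$ is reflexive. Both results are due to James, see \cite{LT}.
\item[(p3)] If $P_i\colon[0,\infty)\to[0,\infty)$ are nonzero convex functions vanishing at $0$, then the completion of $c_{00}$ under the modular norm $\inf\{\lambda>0:\sum_iP_i(|a_i|/\lambda)\leq1\}$ contains $c_0$ or some $\ell_p$ \cite{Woo}, \cite[Section~4.d]{LT}.
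\item[(p4)] The countable scattered orders form the smallest class that contains the orders with at most one point and is closed under sums $K_1<K_2<\cdots$ and $K_1>K_2>\cdots$. This is Hausdorff's theorem, see \cite[Chapter~5]{Ro}.
\end{itemize}

We also need a simple count.

\begin{obs}\label{obs:count}
If $E_1<\dots<E_m$ and $J_1<\dots<J_k$ are intervals, then $E_i\cap J_s\neq\emptyset$ for at most $m+k$ pairs $(i,s)$.
\end{obs}

Indeed, distinct intersecting pairs have distinct values of $i+s$.

\section{Peaked sequences}\label{sec:peaked}

A positive multiple of a peaked sequence is peaked. A dyadic sequence is peaked exactly when, on every interval $[a,b]$ where it is not identically zero, it attains its maximum at most $a$ times. Decreasing a term can destroy the property: $(0,2,1,1,1)$ is peaked, while $(0,0,1,1,1)$ is not.

To make a norming functional peaked, we raise the first term of each of its parts.

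\begin{lemma}\label{lem:major}
For every $g\in W$ there is a peaked sequence $w\geq g$ with $\supp w=\supp g$, such that $w$ equals $1$ at $\min\supp g$ and is at most $\frac12$ elsewhere.
\end{lemma}

\begin{proof}
We use induction on the construction of $W$. For $g=e_n$ take $w=e_n$. Let $g=\frac12(g_1+\dots+g_d)$, put $a_i:=\min\supp g_i$, and let $w^i$ be the sequence obtained for $g_i$. Define
\[
w:=\tfrac12e_{a_1}+\tfrac12(w^1+\dots+w^d).
\]
Then $w\geq g$. Moreover, $w$ equals $1$ at $a_1$, equals $\frac12$ at $a_2,\dots,a_d$, and is at most $\frac14$ elsewhere.

We check \eqref{eq:peaked} on an interval $I$. If $a_1\in I$, then only one term exceeds half of the maximum. If $I$ contains some $a_i$ but not $a_1$, then at most $d-1$ terms do so, and $d\leq a_1<\min I$. If $I$ contains no $a_i$, then it meets the support of at most one $w^i$. In that case $w$ agrees on $I$ with $\frac12w^i$ for some $i$, and the induction hypothesis applies.
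\end{proof}

The raised terms cost only a constant factor in total.

\begin{lemma}\label{lem:three}
Every peaked sequence $w\leq1$ satisfies $w\leq2v$, where $v$ is a sum of at most three elements of $W$.
\end{lemma}

\begin{proof}
Let $v_n$ be the largest power of $2$ that is strictly smaller than $w_n$, with $v_n:=0$ if $w_n=0$. Then $w\leq2v$ and $v\leq\frac12$. If $v$ attains a positive maximum over an interval at $n$, then $w_n$ exceeds half of the maximum of $w$ there. Hence $v$ is peaked.

We claim that if $v\leq2^{-k-1}$ on an interval $J=[a,b]$, then $2^kJv$ is a sum of at most three successive elements of $W$. The case $k=0$ proves the lemma. We use downward induction on $k$. For large $k$ the hypothesis forces $Jv=0$, and the sum is empty.

In general, at most $a$ points of $J$ satisfy $v_n=2^{-k-1}$. The rest of $J$ consists of at most $a+1$ intervals on which $v\leq2^{-k-2}$. By induction, $2^{k+1}Jv$ is a sum of at most
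\[
a+3(a+1)\leq7a
\]
successive elements of $W$. The support of the $i$th of them begins at $a+i-1$ or later. Group together the first $a$ of them, the next $2a$, and the remaining ones, of which there are at most $4a$. These groups begin no earlier than $a$, $2a$ and $4a$, respectively. Thus half of the sum of each nonempty group belongs to $W$, and the claim follows.
\end{proof}

\begin{corollary}\label{cor:T}
The first line of Theorem~\ref{th:T} holds. Moreover, $\|f\|_{T^*}\leq6\|w\|_\infty$ whenever $w\geq|f|$ is peaked.
\end{corollary}

\begin{proof}
The first assertion follows from Lemmas~\ref{lem:major} and~\ref{lem:three}. For the second, it gives $|f(x)|\leq w(|x|)\leq6\|w\|_\infty\|x\|_T$.
\end{proof}

\section{Tools for the dual norm}\label{sec:tools}

Throughout this section $f\in c_{00}$ is a fixed nonzero dyadic sequence. We build a peaked majorant of $f$ from left to right. Each time that this forces a large term, we find a vector in $T$ on which $f$ is large.

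\subsection{Heavy intervals}

For $\lambda>0$, a finite nonempty interval $J$ is \emph{$\lambda$-heavy} if one of the following holds:
\begin{itemize}
\item[(h1)] $f_n\geq\lambda$ for some $n\in J$;
\item[(h2)] $J$ contains more than $\min J$ pairwise disjoint $(\lambda/2)$-heavy intervals.
\end{itemize}
The intervals in (h2) are shorter than $J$, so this is a definition by induction on $|J|$.

\begin{obs}\label{obs:double}
If $J$ satisfies \textup{(h2)}, then the last of the subintervals in \textup{(h2)} begins at $2\min J$ or later. In particular, $\max J\geq2\min J$.
\end{obs}

Indeed, it is preceded by at least $\min J$ points of $J$.

\begin{lemma}\label{lem:vector}
Let $J$ be $\lambda$-heavy, and suppose that $a:=\min J\geq128$. There is a vector $x\geq0$ supported in $J$ such that $f(x)\geq\lambda$ and
\begin{equation}\label{eq:pieces}
\sum_{i=1}^m\|E_ix\|_T\leq1+\frac{64m}{a}
\qquad\text{for all intervals }E_1<\dots<E_m.
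\end{equation}
In particular, $\|x\|_T\leq\frac32$.
\end{lemma}

\begin{proof}
We use induction on $|J|$. In case (h1) take $x=e_n$. Assume (h2), and consider the subintervals that it provides.

Suppose first that at least $a/2$ of them satisfy (h1) for $\lambda/2$. Then there is a set $A\subseteq J$ of size $k\geq a/2$ on which $f\geq\lambda/2$. Put $x:=\frac2k\sum_{n\in A}e_n$, so that $f(x)\geq\lambda$. By \eqref{eq:implicit}, a sum of $r$ distinct unit vectors has norm at most $(r+1)/2$. Hence the left side of \eqref{eq:pieces} is at most $1+m/k\leq1+2m/a$.

Otherwise, at least $a/2$ of the subintervals satisfy (h2) for $\lambda/2$. List these from left to right, and keep the first, the ninth, the seventeenth, and so on. We obtain $J_1<\dots<J_k$ with $k\geq a/16$. Applying Observation~\ref{obs:double} to the seven intervals omitted between two kept ones gives
\begin{equation}\label{eq:gap}
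\min J_{s+1}\geq128\max J_s.
\end{equation}
Let $x_s$ be the vector given by the induction hypothesis for $J_s$ and $\lambda/2$. Put $y:=x_1+\dots+x_k$ and $x:=\frac2ky$. Then $f(x)\geq\lambda$.

We claim that if an interval $E$ meets $r$ of the intervals $J_s$, then
\begin{equation}\label{eq:one}
\|Ey\|_T\leq\frac{r+3}{2}.
\end{equation}
We have $\|Ey\|_\infty\leq\frac32$. By \eqref{eq:implicit}, it remains to estimate $\frac12\sum_i\|F_iy\|_T$ for admissible $F_1<\dots<F_d$ contained in $E$. We may assume that some $F_i$ meets some $J_s$. Let $s$ be the least index for which this happens. Then $d\leq\min F_1\leq\max J_s$. By admissibility,
\[
\frac12\sum_i\|F_ix_s\|_T\leq\|x_s\|_T\leq\frac32.
\]
For $u>s$, the induction hypothesis and \eqref{eq:gap} give
\[
\frac12\sum_i\|F_ix_u\|_T\leq\frac12+\frac{32d}{\min J_u}\leq\frac12+\frac{32}{128^{u-s}}.
\]
At most $r-1$ indices $u>s$ contribute. The total is therefore at most $\frac32+\frac{r-1}2+\frac{32}{127}$, which proves \eqref{eq:one}.

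Finally, \eqref{eq:one} and Observation~\ref{obs:count} yield
\[
\sum_{i=1}^m\|E_ix\|_T\leq\frac2k\cdot\frac{(k+m)+3m}{2}=1+\frac{4m}{k}\leq1+\frac{64m}{a}.\qedhere
\]
\end{proof}

\subsection{The greedy majorant}

We define a dyadic sequence $w$ one term at a time. Suppose that $w_1,\dots,w_{n-1}$ are known. A number $\lambda>0$ is \emph{blocked at $n$} if, for some $a<n$, we have $w\leq\lambda$ on $[a,n-1]$, with equality at $a$ or more points. If $f_n=0$, put $w_n:=0$. Otherwise, let $w_n$ be the least power of $2$ that is at least $f_n$ and is not blocked at $n$. It exists, because no number larger than all previous terms is blocked.

Clearly $w\geq f$ and $\supp w=\supp f$. The sequence $w$ is peaked. Indeed, if a positive maximum on $[a,b]$ were attained $a+1$ times, its value would be blocked at the last of these points.

\begin{lemma}\label{lem:greedy}
Let $\lambda$ be a power of $2$, and let $w_n\geq\lambda$. Let $p$ be the last index before $n$ with $w_p\geq\lambda$, or $p:=0$ if there is none. Then $[p+1,n]$ is $\lambda$-heavy.
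\end{lemma}

\begin{proof}
We use induction on $n-p$, for all $\lambda$ at once. If $f_n\geq\lambda$, then (h1) holds. Otherwise $0<f_n\leq\lambda/2<w_n$, so $\lambda/2$ is blocked at $n$ by some interval $[a,n-1]$. This interval contains no term of size at least $\lambda$, and hence $a\geq p+1$.

Let $n_1<\dots<n_r$ be all the points of $[p+1,n-1]$ at which $w$ equals $\lambda/2$. Then $r\geq a\geq p+1$. Put $n_0:=p$ and $n_{r+1}:=n$. For $1\leq j\leq r+1$ we have $w_{n_j}\geq\lambda/2$, and $n_{j-1}$ is the last earlier index with this property, or $0$ if there is none. By induction, the $r+1$ intervals $[n_{j-1}+1,n_j]$ are $(\lambda/2)$-heavy. Since $r+1>p+1$, condition (h2) holds.
\end{proof}

\section{The dual norm}\label{sec:dual}

The next lemma, together with Corollary~\ref{cor:T}, proves Theorem~\ref{th:T}.

\begin{lemma}\label{lem:dual}
For every $f\in c_{00}$ there is a peaked $w\geq|f|$ with $\|w\|_\infty\leq384\|f\|_{T^*}$.
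\end{lemma}

\begin{proof}
Rounding each nonzero $|f_n|$ up to a power of $2$ at most doubles the norm. It therefore suffices to treat a nonzero dyadic $f$, with the constant $192$.

Let $w$ be the greedy majorant, and put $\lambda:=\|w\|_\infty$. By Lemma~\ref{lem:greedy}, some interval is $\lambda$-heavy. Starting from it, pass repeatedly to the last subinterval provided by (h2). Stop when (h1) holds or seven steps have been made. Each step halves the parameter and, by Observation~\ref{obs:double}, at least doubles the left endpoint.

If we stop at (h1), then $\|f\|_{T^*}\geq\|f\|_\infty\geq\lambda/128$. Otherwise we reach a $(\lambda/128)$-heavy interval that begins at $128$ or later. Lemma~\ref{lem:vector} then gives $\|f\|_{T^*}\geq\frac23\cdot\frac{\lambda}{128}=\frac{\lambda}{192}$.
\end{proof}

The unit ball of $T^*$ is the closed convex solid hull of $W$. Lemmas~\ref{lem:dual} and~\ref{lem:three} show that, up to a constant, convex combinations of length three are enough.

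\begin{corollary}
If $f\in c_{00}$ and $\|f\|_{T^*}\leq1$, then $|f|\leq768(g_1+g_2+g_3)$ for some $g_1,g_2,g_3\in W$.
\end{corollary}

\section{Schlumprecht's norm}\label{sec:S}

Here the large terms are placed between the coordinates, so they add nothing to the sum.

\begin{proof}[Proof of Theorem~\ref{th:S}]
Fix a graded sequence $u$ and indices $n_1<\dots<n_N$. We claim that if $a<b$ and $u_j<\min(u_a,u_b)$ for all $a<j<b$, then
\[
\sum_{j=a+1}^b\min(u_{j-1},u_j)|x_{n_j}|\leq\min(u_a,u_b)\,\big\|[n_{a+1},n_b]x\big\|_S.
\]
This is clear for $b=a+1$. Otherwise, let $\mu$ be the largest of $u_{a+1},\dots,u_{b-1}$, attained exactly at $a_1<\dots<a_r$. Put $a_0:=a$ and $a_{r+1}:=b$. Each pair $(a_{i-1},a_i)$ satisfies the hypothesis of the claim, and $\min(u_{a_{i-1}},u_{a_i})=\mu$. By induction on $b-a$ and by \eqref{eq:S}, the sum is at most
\[
\mu\sum_{i=1}^{r+1}\big\|[n_{a_{i-1}+1},n_{a_i}]x\big\|_S
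\leq\mu\log_2(r+2)\,\big\|[n_{a+1},n_b]x\big\|_S.
\]
Since $u$ is graded, the claim follows. Taking $a=0$ and $b=N$ shows that the supremum in the theorem is at most $\|x\|_S$.

Conversely, we show by induction on $|\supp x|$ that, for $x\neq0$, the value $\|x\|_S$ is attained with all $n_j\in\supp x$. If $\|x\|_S=\|x\|_\infty$, take $N=1$. Otherwise, \eqref{eq:S} gives $k\geq2$ and $E_1<\dots<E_k$ such that
\[
\|x\|_S=\theta\sum_{i=1}^k\|E_ix\|_S,\qquad\theta:=\frac1{\log_2(k+1)}.
\]
Each $E_ix$ is nonzero, since discarding a zero term would give a larger value.

Take optimal indices and graded sequences for the vectors $E_ix$. Multiply these $k$ sequences by $\theta$, and join them by identifying the last term of each with the first term of the next. Then raise the two outer terms to $1$. The resulting sequence $u_0,\dots,u_N$ equals $\theta$ at the $k-1$ junctions and is smaller than $\theta$ at all other inner places.

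The defining condition holds for the pair $(0,N)$, with $r=k-1$. Any other pair $(a,b)$ to which it applies has no junction strictly between $a$ and $b$, so it lies in one of the $k$ sequences. For such a pair, raising the outer terms has not changed $\min(u_a,u_b)$. Hence $u$ is graded. The same remark applies to adjacent pairs, so each coefficient $\min(u_{j-1},u_j)$ is $\theta$ times its former value. The resulting sum is $\theta\sum_i\|E_ix\|_S=\|x\|_S$.
\end{proof}

\section{Chain norms}\label{sec:chain}

\subsection{Scattered orders}

Fix a chain norm over $L$. For $K\subseteq L$, define $\Phi_K$ and the seminorm $\|\cdot\|_K$ by using only the chains with all $t_j\in K$. By convexity, $\Phi_K(x)\leq\|x\|_K$ whenever $\|x\|_K\leq1$. Moreover, $\Phi_K(x)=1$ whenever $\|x\|_K=1$.

Call $K$ \emph{tame} if the following holds. Whenever $\|\cdot\|_K$ is a norm on the linear span of a block sequence, the completion of that span contains $c_0$ or some $\ell_p$. The empty set is vacuously tame. A one-point set is tame, because its seminorm is a weighted maximum.

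\begin{lemma}\label{lem:tame}
Let $K$ be the disjoint union of tame sets $K_1,K_2,\dots$, and assume one of the following:
\begin{itemize}
\item[(c1)] $t\prec t'$ whenever $t\in K_i$, $t'\in K_j$ and $i<j$;
\item[(c2)] $\prec$ is a linear order, and $t'\prec t$ whenever $t\in K_i$, $t'\in K_j$ and $i<j$.
\end{itemize}
Then $K$ is tame.
\end{lemma}

\begin{proof}
Write $\Phi$ and $\|\cdot\|$ for $\Phi_K$ and $\|\cdot\|_K$. Let $Y$ be the span of a block sequence on which $\|\cdot\|$ is a norm. With the convention $\sup\emptyset=0$, put
\[
M_n^N:=\sup\{M_{n,t}:t\in K_k,\ k>N\},\qquad
\Psi(x):=\sum_n\lim_{N\to\infty}M_n^N(|x_n|).
\]
The limit functions are convex. Let $q(x):=\inf\{\lambda>0:\Psi(x/\lambda)\leq1\}$.

We have $\Psi\leq\Phi$, and hence $q\leq\|\cdot\|$. Indeed, each of the finitely many nonzero terms of $\Psi(x)$ can be approximated using points of $K_k$ for infinitely many $k$. We can choose these values of $k$ to increase with $n$ in case (c1), and to decrease with $n$ in case (c2). The chosen points then form a chain.

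Suppose that $q$, or one of the seminorms $\|\cdot\|_{K_k}$, is equivalent to $\|\cdot\|$ on the span of a block sequence in $Y$. Then we are done, by (p3) or by the tameness of $K_k$. Assume that this does not happen.

For any one of these seminorms and any $\varepsilon>0$, the span of every block sequence in $Y$ contains a normalized block sequence $(z_i)$ on which the seminorm is at most $\varepsilon2^{-i}$. On the span of $(z_i)$ it is then at most $\varepsilon\|\cdot\|$. By repeating this, we can make any finite number of the seminorms small at once. We can therefore choose, alternately, successive normalized vectors $y_i\in Y$ and integers $0=N_0<N_1<\cdots$ such that
\[
\Psi(y_i)+\sum_{k\leq N_{i-1}}\Phi_{K_k}(y_i)<2^{-i-2},\qquad
\sum_nM_n^{N_i}(|y_i(n)|)<\Psi(y_i)+2^{-i-2}.
\]

Let $B_i$ be the union of the sets $K_k$ with $N_{i-1}<k\leq N_i$. Consider a chain sum for $\sum a_iy_i$, where $\max|a_i|\leq1$. The pairs $(n,t)$ with $n\in\supp y_i$ and $t\notin B_i$ contribute at most $2^{-i-1}$. Together, over all $i$, such pairs contribute at most $\frac12$.

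In case (c2), a chain can meet $\supp y_i\times B_i$ for at most one $i$. Thus $\Phi(\sum a_iy_i)\leq\frac32$ whenever $\max|a_i|\leq1$, and $(y_i)$ is equivalent to the basis of $c_0$.

In case (c1), put $P_i(u):=\Phi_{B_i}(uy_i)$. These functions are convex, and $P_i(1)\geq\frac34$. Chains in the sets $\supp y_i\times B_i$ can be concatenated. Hence
\[
\sum_iP_i(|a_i|)\leq\Phi\Big(\sum_ia_iy_i\Big)\leq\sum_iP_i(|a_i|)+\frac12,
\]
where the first inequality always holds and the second holds if $\max|a_i|\leq1$. The latter condition follows from $\sum P_i(|a_i|)\leq\frac12$. Consequently, $\|\sum a_iy_i\|$ lies between the modular norm of $(a_i)$ defined by $(P_i)$ and twice that norm. Now (p3) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:chain}\textup{(i)}]
If $\prec$ is $\neq$, apply Lemma~\ref{lem:tame} to a partition of $L$ into sets with at most one point. If $\prec$ is a scattered order, use Lemma~\ref{lem:tame} and (p4). In both cases $L$ is tame, and (p1) finishes the proof.
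\end{proof}

\subsection{The dyadic rationals}

The norm \eqref{eq:dyadic} depends only on the ordered list of the nonzero numbers $|x_n|$. The unit vectors therefore form a subsymmetric basis.

\begin{lemma}\label{lem:lp}
Let $1\leq r\leq m$ and $N:=\binom mr$. For successive vectors $y_1,\dots,y_N$ we have
\[
\Big\|\sum_{i=1}^Ny_i\Big\|_\rho\geq\frac1{2^r(m+1)}\sum_{i=1}^N\|y_i\|_\rho.
\]
\end{lemma}

\begin{proof}
Let $u_1<\dots<u_N$ be the integers in $[0,2^m-1]$ with digit sum $r$. The maps $\phi_i(t):=(u_i+t)/2^m$ are increasing on $\D$, and their ranges are successive. If $t=k/2^l$ with $k$ odd, then
\[
\rho(\phi_i(t))=\frac1{(m+l)\,2^{r+s(k)}}\geq\frac{\rho(t)}{2^r(m+1)}.
\]
For each $i$ take an almost optimal chain over $\supp y_i$, apply $\phi_i$ to it, and concatenate the results.
\end{proof}

\begin{lemma}\label{lem:l1}
No block sequence is equivalent, in the norm $\|\cdot\|_\rho$, to the basis of $\ell_1$.
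\end{lemma}

\begin{proof}
Suppose otherwise, and let $y_0,y_1,\dots$ be a normalized block sequence as in (p2). Choose an integer $M\geq10\sum_n|y_0(n)|$. Put $N:=10M$ and $z:=\frac1N(y_1+\dots+y_N)$. Then $\|z\|_\rho\leq1$ and $\|y_0+z\|_\rho\geq\frac95$.

Consider any chain. We have $\rho(t)<1/M$ for $t<2^{-M}$. So if all points of the chain over $\supp y_0$ lie below $2^{-M}$, its sum for $y_0+z$ is at most $\frac1{10}+1$.

Otherwise, all its points over $\supp z$ lie above $2^{-M}$. Each of them either equals some $2^{-a}$ or lies in some $I_a:=(2^{-a},2^{1-a})$, where $1\leq a\leq M$. Each point $2^{-a}$ is used at most once and contributes at most $1/N$.

The map $t\mapsto2^at-1$ is increasing and sends $I_a\cap\D$ into $\D$. It removes one binary digit $1$ and decreases the denominator, so it at least doubles $\rho$. Hence the points in $I_a$ contribute at most $\frac12\|E_az\|_\rho$, where $E_a$ is the smallest interval containing their indices. The intervals $E_a$ are pairwise disjoint, so Observation~\ref{obs:count} gives $\sum_a\|E_az\|_\rho\leq(N+M)/N$. The whole chain sum is therefore at most
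\[
1+\frac MN+\frac{N+M}{2N}=\frac{33}{20}.
\]
In both cases the sum is at most $\frac{33}{20}<\frac95$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:chain}\textup{(ii)}]
Fix $r$. By Lemma~\ref{lem:lp}, there is $c_r>0$ such that every normalized block sequence satisfies $\|y_1+\dots+y_N\|_\rho\geq c_rN^{1-1/r}$ for all $N=\binom mr$ with $m\geq r$. Since $r$ is arbitrary, no such sequence is equivalent to the basis of $c_0$, or of $\ell_p$ with $p>1$. Lemma~\ref{lem:l1} excludes $p=1$. The conclusion follows from (p1) and (p2).

For the last assertion of the theorem, a linear order that is not scattered contains a copy of $\D$. Put $M_{n,t}(u):=\rho(t)u$ on this copy and $M_{n,t}:=0$ elsewhere. The resulting chain norm is \eqref{eq:dyadic}.
\end{proof}

\section{Open problems}\label{sec:open}

If unrestricted arithmetic on the indices is allowed, closed formulas exist for a reason that has nothing to do with geometry.

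\begin{obs}\label{obs:dioph}
Let $G$ be a nonempty recursively enumerable set of finitely supported rational sequences with terms in $[-1,1]$. There are $k\in\N$ and a rational function $R$ with integer coefficients such that, for all $x\in c_{00}$,
\[
\sup_{g\in G}g(x)=\sup_{a\in\N}\ \sum_nx_n\sup_{y\in\N^k}R(a,n,y).
\]
\end{obs}

\begin{proof}
Let $(g^a)_{a\in\N}$ be a computable enumeration of $G$. By the Davis--Putnam--Robinson--Matiyasevich theorem, every recursively enumerable subset of $\N^4$ is Diophantine \cite{Ma}. Thus there is an integer polynomial $Q$ such that $g^a_n+2=u/v$ if and only if $Q(a,n,u,v,z)=0$ for some tuple $z$ of positive integers. Put $y:=(u,v,z)$ and $R:=\frac uv(1-Q^2)-2$. Then $R=g^a_n$ when $Q=0$, and $R\leq-2$ otherwise.
\end{proof}

This applies to the hereditarily indecomposable space presented in \cite{AT}, once its coding function is chosen to be computable. The resulting formula merely encodes the construction, which leaves the following question.

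\begin{problem}
Is there a hereditarily indecomposable space whose norming set is given by a condition as simple as \eqref{eq:peaked}, with no coding function?
\end{problem}

Theorem~\ref{th:chain} determines which orders can carry a counterexample, but not which weights give one.

\begin{problem}
Characterize the bounded functions on $\D$ which, used in place of $\rho$ in \eqref{eq:dyadic}, define a space containing neither $c_0$ nor any $\ell_p$.
\end{problem}

Finally, each of the formulas in Theorems~\ref{th:T}--\ref{th:chain} optimizes over an auxiliary sequence. We do not know whether this can be avoided without the arithmetic used in Observation~\ref{obs:dioph}.

\begin{problem}
Suppose that a norm on $c_{00}$ is given by a fixed finite expression built from the coordinates by field operations, real powers, and sums and maxima over the support. Suppose also that indices may only be compared with each other, and that the expression contains no other tests. Must the completion contain $c_0$ or some $\ell_p$?
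\end{problem}

\end{document}
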